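\documentclass[11pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[ruled,vlined]{algorithm2e}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\inner}[2]{\langle #1,#2\rangle}
\newcommand{\sdpc}{\mathsf{SDP}_{\mathrm{cut}}}
\newcommand{\sdpb}{\mathsf{SDP}_{\mathrm{bip}}}
\newcommand{\vol}{\mathrm{vol}}
\numberwithin{equation}{section}

\title{Finding Sparse Cuts and Bipartite Subgraphs\\ in Graphs with Excluded Minors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Graph partitioning has two classical kinds of approximation guarantee. Semidefinite programming gives the ratio $O(\sqrt{\log n})$ on every $n$-vertex graph, and linear programming gives $O(\log h)$ on graphs with no $K_h$ minor. In this work we obtain the ratio $O(\sqrt{\log h})$ for uniform sparsest cut, sparsest vertex cut, treewidth and odd cycle transversal, in time polynomial in the input size and independent of $h$. For Min-UnCut it suffices to exclude an \emph{odd} $K_t$ minor, and the ratio is $O(\sqrt{\log t})$. For vertex cuts our bound matches the integrality gap of the relaxation.
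\end{abstract}

\section{Introduction}

Convex relaxations turn a graph partitioning problem into a question about a finite metric space, and the geometry of that space determines the quality of the resulting algorithm. Leighton and Rao~\cite{LR} used this approach to approximate the uniform sparsest cut within $O(\log n)$, and their bound has since been improved in two directions. Arora, Rao and Vazirani~\cite{ARV} strengthened the relaxation and obtained $O(\sqrt{\log n})$. Klein, Plotkin and Rao~\cite{KPR} restricted the input to graphs with no $K_h$ minor, and a sequence of works ending with Conroy and Filtser~\cite{CF} brought the ratio for these graphs down to $O(\log h)$. It is natural to ask whether the two improvements can be had at once. Lee and Sidiropoulos~\cite{LS} showed that they can for graphs of genus $g$, where the ratio is $O(\sqrt{\log g})$. As far as we know, the case of a general excluded minor has remained open.

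\subsection{Our contribution}

We answer this question positively, and prove two main results.

Our first result is an $O(\sqrt{\log h})$-approximation for the sparsest cut with product demands in $K_h$-minor-free graphs, with costs on edges, on vertices, or on both. It implies the same ratio for treewidth. The algorithm is not given $h$, and its running time is a fixed polynomial. Every graph excludes $K_h$ for some $h\le\min\{n+1,\ \mathrm{tw}+2,\ O(\sqrt{g+1})\}$, where $\mathrm{tw}$ is its treewidth and $g$ its genus. Hence this single bound contains the ratios $O(\sqrt{\log n})$ of~\cite{ARV}, $O(\sqrt{\log \mathrm{tw}})$ of~\cite{FHL} and $O(\sqrt{\log g})$ of~\cite{LS}, and it improves the ratio of~\cite{CF} quadratically.

Our second result concerns making a graph bipartite. We obtain the ratio $O(\sqrt{\log h})$ for both edge deletion (Min-UnCut) and vertex deletion (odd cycle transversal). Excluding a minor is an unnecessarily strong assumption here, since bipartite graphs contain arbitrarily large clique minors. We show that the integrality gap of both problems is $O(\sqrt{\log t})$ whenever the graph has no odd $K_t$ minor, and for Min-UnCut we attain this ratio in polynomial time.

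Both results come from one observation about the chaining argument of~\cite{ARV}. When its steps are measured in the shortest-path metric of the input graph, a chain never leaves a small ball. If every vector is first replaced by a nearby representative, the loss therefore depends only on the number of representatives used in one ball. An excluded minor bounds this number by a polynomial in $h$. The argument also allows fractional representatives, which we find by convex programming, so no structural decomposition is ever computed.

\subsection{Related work}

The $O(h^3)$ bound of~\cite{KPR} is improved to $O(h^2)$ in~\cite{FT}, to $O(h)$ in~\cite{AGGNT}, and to $O(\log h)$ in~\cite{CF}. We use the sparse covers of~\cite{CF} as a black box. Both the linear and the semidefinite approach are extended to vertex cuts and treewidth in~\cite{FHL}. Better ratios are known in special classes if the running time may be exponential in the parameter, for example on graphs of bounded treewidth~\cite{GTW}.

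Our chaining argument is that of~\cite{ARV,Lee}, in the form based on expectations and variances given by Barak and Steurer~\cite{BS}. The work closest to ours in technique is that of Chang, Naor and Ren~\cite{CNR}, who localise this argument by passing to representatives and obtain bounds in terms of the volume growth of the metric. Volume growth is unbounded even on trees, and we use sparse covers in its place.

For Min-UnCut, the ratio $O(\sqrt{\log n})$ is due to~\cite{ACMM}. We follow their iteration on the volume of the relaxation, together with the two-sided thresholds of~\cite{Tre}. The algorithm of~\cite{AL} has ratio $O(h)$ on $K_h$-minor-free graphs, which becomes $O(\log h)$ with~\cite{CF}. Guenin~\cite{Gue} shows that the linear relaxation is exact when there is no odd $K_5$ minor. Some dependence on $t$ is necessary, as every constant ratio is $\mathsf{NP}$-hard on general graphs~\cite{OAI}. A decomposition of odd-minor-free graphs is given in~\cite{DHK}. We need a version with polynomial parameters, and derive it from~\cite{GGRSV} by cutting off clique minors in the manner of~\cite{RS,GM}.

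\subsection{Organisation}

Section~\ref{sec:prelim} defines the problems and their relaxations, and Section~\ref{sec:base} explains where the existing methods stop. Section~\ref{sec:alg} presents the rounding procedure and the main theorem, which we prove in Section~\ref{sec:analysis}. The structural lemma for odd minors is proved in Section~\ref{sec:odd}.

\section{Preliminaries}\label{sec:prelim}

\paragraph{Graphs.}
Let $G=(V,E)$ be a graph with $n$ vertices, and let $h,t\ge3$. A \emph{$K_h$-model} consists of $h$ disjoint, connected and pairwise adjacent vertex sets, called \emph{branch sets}, and $G$ has a $K_h$ minor if it has such a model. It has an \emph{odd $K_t$ minor} if it contains $t$ disjoint trees, each properly $2$-coloured, such that every two trees are joined by a monochromatic edge. Both excluded-minor properties pass to subgraphs.

Given edge lengths $\lambda\ge0$, we write $\ell$ for the shortest-path distance and $B(x,r)\triangleq\{y:\ell(x,y)\le r\}$. Distances may be zero or infinite. We write $a_+\triangleq\max\{a,0\}$.

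\begin{theorem}[Sparse covers, \cite{CF}]\label{thm:cover}
There is an absolute constant $\beta\ge1$ such that, for every $K_h$-minor-free graph with edge lengths and every $\Delta>0$, there is a family of vertex sets, called clusters, with the following properties. Any two vertices of a cluster are at distance at most $\Delta$ in the graph, every ball of radius $\Delta/\beta$ is contained in a cluster, and every vertex belongs to $h^{O(1)}$ clusters.
\end{theorem}

Edges of length zero can be contracted before the theorem is applied. Throughout the paper we fix the absolute constants
\[
\tau\triangleq10^{-3},\qquad \sigma\triangleq1/16,\qquad \Delta\triangleq\tau^2/3,\qquad \rho\triangleq\Delta/(18\beta).
\]

\paragraph{Sparse cuts.}
Every $z\in V\cup E$ has a cost $c_z\in[0,\infty]$, and we assume that a solution of finite value exists. Let $\pi$ be a probability measure on $V$. A \emph{cut} is a partition $(L,S,R)$ of $V$, and its \emph{sparsity} is
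\[
\frac{c(S)+c(E(L,R))}{\pi(L\cup S)\,\pi(R\cup S)},
\]
provided that the denominator is positive. Infinite vertex costs give the usual sparsest cut problem, and infinite edge costs give the vertex cuts of~\cite{FHL}. Hypergraph cuts are the case in which $G$ is an incidence graph and only the hyperedge vertices have finite cost.

The relaxation has a vector $v_x$ for every vertex and a number $s_z\ge0$ for every $z\in V\cup E$. We require $s_z=0$ when $c_z=\infty$, and use $0\cdot\infty=0$. Let
\[
d(x,y)\triangleq\norm{v_x-v_y}^2,\qquad \bar d\triangleq\sum_{x,y}\pi(x)\pi(y)d(x,y),\qquad \lambda(xy)\triangleq s_x+s_y+s_{xy}.
\]
Then $\sdpc$ is the minimum of $\sum_z c_zs_z$ subject to the triangle inequalities for $d$ and
\begin{equation}\label{eq:sdpc}
d(x,y)\le\lambda(xy)\quad(xy\in E),\qquad\qquad \bar d+2\sum_x\pi(x)s_x=1.
\end{equation}
Given a cut, let $v$ be the indicator of $L$ and $s$ the indicator of $S\cup E(L,R)$. The left-hand side of the last constraint is then $2\pi(L)\pi(R\cup S)+2\pi(S)\ge 2\pi(L\cup S)\pi(R\cup S)$. Rescaling shows that $\sdpc$ is at most the minimum sparsity.

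\paragraph{Bipartisation.}
A \emph{bipartisation} is a set of vertices and edges whose deletion leaves a bipartite graph. Infinite vertex costs give Min-UnCut, and infinite edge costs give odd cycle transversal. We define $\sdpb$ as the minimum of $\sum_zc_zs_z$ over $s$ as above and unit vectors $v_x$, where the squared distances between the $2n$ vectors $\pm v_x$ satisfy the triangle inequalities and
\begin{equation}\label{eq:sdpb}
\norm{v_x+v_y}^2\le\lambda(xy)\qquad(xy\in E).
\end{equation}
Taking $v_x=\pm1$, and $s_z=4$ on the deleted elements, shows that $\sdpb$ is at most four times the minimum cost. As is customary, we ignore the arbitrarily small error in solving semidefinite programs.

\paragraph{Gaussians.}
If $\xi$ is a centred Gaussian with standard deviation $\nu>0$, then for $a\ge 0$
\begin{equation}\label{eq:gauss}
\Pr[\,|\xi|<a\,]\le0.8\,a/\nu\qquad\text{and}\qquad \E(\xi-a)_+\le\nu\,\mathrm e^{-a^2/(2\nu^2)}.
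\end{equation}
By the Gaussian Poincar\'e inequality, a $\tau$-Lipschitz function of a standard Gaussian vector has variance at most $\tau^2$.

\section{Baseline Algorithms}\label{sec:base}

Two natural approaches fail for different reasons.
\begin{enumerate}
\item \emph{Using only the lengths.} Rounding with a random low-diameter partition ignores the vectors, so it is limited by the integrality gap of the linear relaxation. A constant-degree expander with $\Theta(h)$ vertices, fewer than $h$, has no $K_h$ minor and has gap $\Omega(\log h)$~\cite{LR}.
\item \emph{Using one vector per cluster.} One could apply~\cite{ARV} to the centres of a low-diameter partition. However, a star with long edges already needs $n$ clusters, so the resulting bound is still $O(\sqrt{\log n})$.
\end{enumerate}
The second approach counts too much, because far-apart clusters never interact during the rounding. We will count clusters one ball at a time. For odd minors there is a further difficulty: the class contains bipartite expanders, so Theorem~\ref{thm:cover} fails for it.

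\section{Local rounding and the algorithm}\label{sec:alg}

\subsection{Assignments of small load}

Let $(X,\ell)$ be a finite metric space, again allowing zero and infinite distances, and let $Y\subseteq X$. An \emph{assignment} on $Y$ gives every $y\in Y$ a probability distribution $p(y,\cdot)$ supported on $B(y,\Delta)$. Its \emph{load} is
\begin{equation}\label{eq:load}
\max_{x\in X}\ \sum_{z\in X}\ \max_{y\in Y\cap B(x,\rho)}p(y,z),
\end{equation}
where an empty maximum is zero. When the distributions are point masses, the load is the largest number of representatives used in a ball of radius $\rho$. For a given $Y$, minimising the load is a linear program.

\begin{lemma}\label{lem:minor}
A $K_h$-minor-free graph with edge lengths has an assignment on $V$ of load $h^{O(1)}$.
\end{lemma}
\begin{proof}
Apply Theorem~\ref{thm:cover} and fix a representative vertex in each cluster. Assign $y$ to the representative of a cluster $C(y)\supseteq B(y,18\rho)$. If $y\in B(x,\rho)$, then $C(y)$ is one of the $h^{O(1)}$ clusters containing $x$.
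\end{proof}

For odd minors, we show that the vertices left out of the assignment already have a good partial $2$-colouring. The proof is in Section~\ref{sec:odd}.

\begin{lemma}\label{lem:odd}
Let $G$ have no odd $K_t$ minor, and let $\lambda$ be edge lengths under which every closed walk with an odd number of edges has length at least $4$. Then there are a set $Y\subseteq V$, an assignment on $Y$ of load $t^{O(1)}$, and a function $\varphi:V\to[-1,1]$ such that $|\varphi(x)|=1$ for $x\notin Y$ and $|\varphi(x)+\varphi(y)|\le2\lambda(xy)/\rho$ for every edge $xy$.
\end{lemma}

\subsection{The local projection and our algorithm}

Suppose that every $x\in X$ has a vector $v_x$, and that
\begin{equation}\label{eq:dom}
\norm{v_x-v_y}^2\le\ell(x,y)\qquad\text{for all }x,y\in X.
\end{equation}
For an assignment of load $N$ on a non-empty set, we define
\begin{equation}\label{eq:delta}
\omega\triangleq\tau\bigl(1+\sqrt{2\ln N}\bigr),\qquad K\triangleq\lceil2\omega/\sigma\rceil,\qquad \delta\triangleq\rho/K=\Omega\bigl(1/\sqrt{\log 2N}\bigr).
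\end{equation}
Algorithm~\ref{alg:main} averages the vectors according to the assignment and projects them onto a random line. It then discards points until no close pair is stretched by the projection. Each of our algorithms solves a relaxation, computes an assignment, calls Algorithm~\ref{alg:main}, and applies a threshold to a function built from the output.

\begin{algorithm}[h]
\SetKwInOut{Input}{Input}\SetKwInOut{Output}{Output}
\Input{$(X,\ell)$, vectors satisfying \eqref{eq:dom}, an assignment $p$ on $Y$, weights $\mu:Y\to\R_{\ge0}$}
\Output{A function $F:Y\to\R$ and a set $D\subseteq Y$}
Set $u_y:=\sum_z p(y,z)v_z$ for every $y\in Y$\\
Draw a standard Gaussian vector $g$, and set $F(y):=\inner{g}{u_y}$\\
Call $\{x,y\}\subseteq Y$ a \emph{conflict} if $\ell(x,y)\le\delta$ and $|F(x)-F(y)|\ge\sigma$\\
Give every $y\in Y$ the capacity $\mu(y)$\\
\For{every conflict $\{x,y\}$, following a fixed order of all pairs}{
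Let $m_{xy}$ be the smaller remaining capacity of $x$ and $y$, and subtract it from both}
\Return $F$ and the set $D$ of points with remaining capacity zero
\caption{\textsc{LocalProjection}}\label{alg:main}
\end{algorithm}

\begin{theorem}[Main Result]\label{thm:main}
The following statements hold for every graph $G$ with vertex and edge costs.
\begin{enumerate}
\item If $G$ has no $K_h$ minor, then for every $\pi$ an algorithm finds a cut of sparsity $O(\sqrt{\log h})\cdot\sdpc$.
\item If $G$ has no $K_h$ minor, then an algorithm finds a bipartisation of expected cost $O(\sqrt{\log h})\cdot\sdpb$.
\item If $G$ has no odd $K_t$ minor, then it has a bipartisation of cost $O(\sqrt{\log t})\cdot\sdpb$. For Min-UnCut, an algorithm finds one with this expected cost.
\end{enumerate}
The algorithms are randomised and are not given $h$ or $t$. Their expected running time is bounded by a fixed polynomial in the input size.
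\end{theorem}

An $\alpha$-approximation for vertex cuts with unit costs and arbitrary $\pi$, available on all induced subgraphs of $G$, gives in polynomial time a tree decomposition of width $O(\alpha\cdot\mathrm{tw}(G))$~\cite{BGHK,FHL}. Hence the first statement has the following consequence.

\begin{corollary}
Given a $K_h$-minor-free graph $G$, a tree decomposition of width $O(\sqrt{\log h})\cdot\mathrm{tw}(G)$ can be found in expected polynomial time.
\end{corollary}

\subsection{Dealing with the conflicts}

By convexity, $\norm{u_y-v_y}\le\sqrt\Delta\le\tau$, so averaging hardly moves the vectors. It remains to show that few points are discarded.

\begin{lemma}\label{lem:chain}
If $x,y\in Y\setminus D$ and $|F(x)-F(y)|\ge\sigma$, then $\ell(x,y)>\delta$. Moreover, $\E\,\mu(D)\le\mu(Y)/100$.
\end{lemma}
\begin{proof}
Processing a conflict exhausts one of its two points, which gives the first statement. For the second, we define for $x\in Y$ and $0\le k\le K$
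\[
H_k(x)\triangleq\max_{y\in Y\cap B(x,k\delta)}\bigl(F(y)-F(x)\bigr)\ \ge0 .
\]

We first bound the variance and the mean of $H_k(x)$. Fix $x$ and let $q_z\triangleq\max_{y\in Y\cap B(x,\rho)}p(y,z)$, so that $\sum_zq_z\le N$. If $q_z>0$ and $p(x,z')>0$, then $\ell(z,z')\le2\Delta+\rho\le\tau^2$. By \eqref{eq:dom} and convexity, $\norm{v_z-u_x}\le\tau$ whenever $q_z>0$, and so $\norm{u_y-u_x}\le\tau$ for $y\in Y\cap B(x,\rho)$. Thus $H_k(x)$ is a $\tau$-Lipschitz function of $g$, and its variance is at most $\tau^2$. For every $a\ge0$ and $y\in Y\cap B(x,\rho)$,
\[
F(y)-F(x)=\sum_zp(y,z)\inner{g}{v_z-u_x}\le a+\sum_zq_z\bigl(\inner{g}{v_z-u_x}-a\bigr)_+ .
\]
The right-hand side does not depend on $y$. Taking $a=\tau\sqrt{2\ln N}$ and using \eqref{eq:gauss} gives $\E H_K(x)\le\omega$.

Let $m^-_x$ be the sum of $m_{xy}$ over the conflicts in which $x$ has the smaller $F$-value, and $m^+_x$ the sum over those in which it has the larger one. Replacing $g$ by $-g$ changes neither the conflicts nor the numbers $m_{xy}$, and it exchanges $m_x^-$ and $m_x^+$. These two variables therefore have a common mean $m_x$. Writing $M\triangleq\sum_xm_x$, we have $\E\,\mu(D)\le2M$.

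If $\{x,y\}$ is a conflict with $F(x)<F(y)$ and $k<K$, then $B(y,k\delta)\subseteq B(x,(k+1)\delta)$, so $H_{k+1}(x)\ge H_k(y)+\sigma$. Multiplying by $m_{xy}$ and summing gives
\begin{equation}\label{eq:step}
\sum_xm^-_xH_{k+1}(x)\ \ge\ \sum_xm^+_xH_k(x)+\sigma\sum_xm_x^- .
\end{equation}
Since $0\le m_x^\pm\le\mu(x)$, the Cauchy--Schwarz inequality and the variance bound imply for every $j\le K$ that
\[
\sum_x\bigl|\E[m_x^\pm H_j(x)]-m_x\,\E H_j(x)\bigr|\le\tau\sum_x\sqrt{\mu(x)m_x}\le\tau\sqrt{\mu(Y)M}.
\]
Taking expectations in \eqref{eq:step}, we obtain
\[
\sum_xm_x\bigl(\E H_{k+1}(x)-\E H_k(x)\bigr)\ge\sigma M-2\tau\sqrt{\mu(Y)M}.
\]
Summed over $k=0,\dots,K-1$, the left-hand side is at most $\omega M\le K\sigma M/2$. Hence $\sigma M/2\le2\tau\sqrt{\mu(Y)M}$, and $2M\le32\tau^2\mu(Y)/\sigma^2\le\mu(Y)/100$.
\end{proof}

\section{Analysis of Algorithm~\ref{alg:main}}\label{sec:analysis}

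We prove the first statement of Theorem~\ref{thm:main} in Section~\ref{sec:cuts}, and the other two in Section~\ref{sec:bip}. In both cases we first construct a real function on the vertices, and then apply a threshold.

\subsection{Finding a sparse cut}\label{sec:cuts}

For $f:V\to\R$, let $\Sigma(f)\triangleq\sum_{x,y}\pi(x)\pi(y)|f(x)-f(y)|$.

\begin{lemma}\label{lem:line}
Given a feasible solution of \eqref{eq:sdpc} on a $K_h$-minor-free graph, we can find in expected polynomial time a function $f$ with $|f(x)-f(y)|\le\lambda(xy)$ for every edge and $\Sigma(f)=\Omega(\bar d/\sqrt{\log h})$.
\end{lemma}
\begin{proof}
If $\bar d=0$, take $f=0$. Otherwise we scale $d$ and $\lambda$ so that $\bar d=1$. The triangle inequalities give \eqref{eq:dom} with $X=V$.

Suppose first that some vertex $o$ has $\pi(\{x:d(o,x)\le1/4\})\ge1/4$, and let $f=d(o,\cdot)$. The triangle inequality gives the bound on the edges, and also $\sum_y\pi(y)f(y)\ge1/2$. Hence $\Sigma(f)\ge\frac14\sum_y\pi(y)(f(y)-\frac14)\ge\frac1{16}$.

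Otherwise, the pairs with $d(x,y)>1/4$ have $(\pi\times\pi)$-measure at least $3/4$. We compute an assignment on $V$ of minimum load, and run Algorithm~\ref{alg:main} with $\mu=\pi$. By Lemma~\ref{lem:minor}, $\delta=\Omega(1/\sqrt{\log h})$. Each of these pairs has $\norm{u_x-u_y}\ge1/2-2\tau$, so by \eqref{eq:gauss} it satisfies $|F(x)-F(y)|\ge2\sigma$ with probability at least $3/4$. The pairs with $|F(x)-F(y)|\ge2\sigma$ therefore have expected measure more than $1/2$.

Let $a$ be the midpoint of the interval of $\pi$-medians of $F$. Each such pair has a point with $|F-a|\ge\sigma$, so these points have expected measure at least $1/4$. Define $P\triangleq\{F\le a\}$ and $Q\triangleq\{F\ge a+\sigma\}$. Then $\pi(P)\ge1/2$, and $\E\,\pi(Q)\ge1/8$ by the symmetry between $g$ and $-g$. As $P$ and $Q$ are disjoint, Lemma~\ref{lem:chain} gives
\[
\E\bigl[\pi(P\setminus D)\,\pi(Q\setminus D)\bigr]\ge\E\bigl[\pi(P)\pi(Q)-\pi(D)\bigr]\ge\frac1{16}-\frac1{100}\ge\frac1{20}.
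\]
The function $f\triangleq\min\{\delta,\ell(\cdot,P\setminus D)\}$ satisfies the bound on the edges. It is $0$ on $P\setminus D$, and it is $\delta$ on $Q\setminus D$ by Lemma~\ref{lem:chain}. Hence $\E\,\Sigma(f)\ge\delta/10$. Since $\Sigma(f)\le\delta$ always, we have $\Sigma(f)\ge\delta/20$ with probability at least $1/20$, and we repeat until this happens.
\end{proof}

\begin{proof}[Proof of the first statement of Theorem~\ref{thm:main}]
Apply Lemma~\ref{lem:line} to an optimal solution. As in~\cite{FHL}, for $\theta\in\R$ let $S_\theta\triangleq\{x:|f(x)-\theta|<s_x\}$. Put each remaining vertex in $L_\theta$ if $f(x)\le\theta$, and in $R_\theta$ otherwise.

A vertex $x$ is in $S_\theta$ for a set of thresholds of measure $2s_x$. An edge $xy$ with $f(x)\le f(y)$ joins $L_\theta$ to $R_\theta$ only if $f(x)+s_x\le\theta\le f(y)-s_y$, which holds on a set of measure at most $s_{xy}$. The integral of the cost over $\theta$ is therefore at most $2\cdot\sdpc$.

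If $f(x)\le\theta<f(y)$, then $x\in L_\theta\cup S_\theta$ and $y\in R_\theta\cup S_\theta$. Moreover, both of these sets contain $S_\theta$, and one of them has measure at least $1/2$. Hence
\[
\int\pi(L_\theta\cup S_\theta)\,\pi(R_\theta\cup S_\theta)\,\mathrm d\theta\ \ge\ \max\Bigl\{\frac{\Sigma(f)}2,\ \sum_x\pi(x)s_x\Bigr\}=\Omega\Bigl(\frac1{\sqrt{\log h}}\Bigr),
\]
where we use the normalisation in \eqref{eq:sdpc}. So one of the $O(n)$ distinct threshold cuts has the claimed sparsity.
\end{proof}

\subsection{Finding a bipartite subgraph}\label{sec:bip}

\begin{lemma}\label{lem:sign}
Consider a feasible solution of \eqref{eq:sdpb} and a probability measure $\mu$ on $V$. In each of the following settings there are a number $\Lambda$ and a random $f:V\to[-1,1]$ with $\E\sum_x\mu(x)|f(x)|\ge1/10$ and the stated properties.
\begin{enumerate}
\item[(a)] If $G$ has no $K_h$ minor, then $\Lambda=O(\sqrt{\log h})$ and $|f(x)+f(y)|\le\Lambda\lambda(xy)$ for every edge.
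\item[(b)] If $G$ has no odd $K_t$ minor, then $\Lambda=O(\sqrt{\log t})$ and $|f(x)+f(y)|\le\Lambda\lambda(xy)$ for every edge.
\item[(c)] If $G$ has no odd $K_t$ minor, then $\Lambda=O(\sqrt{\log t})$ and $\E|f(x)+f(y)|\le\Lambda\lambda(xy)$ for every edge.
\end{enumerate}
In (a) and (c), we can compute $\Lambda$ and sample $f$ in polynomial time.
\end{lemma}
\begin{proof}
The double cover of $G$ has vertex set $X=V\times\{\pm1\}$, and an edge of length $\lambda(xy)$ between $(x,\varepsilon)$ and $(y,-\varepsilon)$ for every $xy\in E$ and each sign $\varepsilon$. Let $\tilde\ell$ be its shortest-path distance, and give $(x,\varepsilon)$ the vector $\varepsilon v_x$. The triangle inequalities imply \eqref{eq:dom} for $\tilde\ell$. In particular, $(x,1)$ and $(x,-1)$ are at distance at least $4$, which is the hypothesis on odd closed walks in Lemma~\ref{lem:odd}.

Suppose that we have an assignment $p$ of load $N$ on a set $Y\subseteq V$ with $\mu(Y)\ge1/2$. We lift it to $Y\times\{\pm1\}$ as follows. For each pair $y,z$ with $p(y,z)>0$, fix a shortest path between them, say with $j$ edges, and let $(y,\varepsilon)$ give mass $p(y,z)$ to $(z,(-1)^j\varepsilon)$. A ball of $X$ projects into a ball of $G$ of the same radius, so the lifted assignment has load at most $2N$. We run Algorithm~\ref{alg:main} on it with weights $\mu(y)/2$. Notice that $F(y,-\varepsilon)=-F(y,\varepsilon)$.

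Let $T$ consist of the points $(y,\varepsilon)$ such that $F(y,\varepsilon)\ge\sigma/2$ and neither copy of $y$ is in $D$. Define
\[
\eta\triangleq\bigl(1-\tilde\ell(\cdot,T)/\delta\bigr)_+,\qquad f(x)\triangleq\eta(x,1)-\eta(x,-1).
\]
Since $\eta$ is $(1/\delta)$-Lipschitz, every edge satisfies $|f(x)+f(y)|\le2\lambda(xy)/\delta$. If $(y,\varepsilon)\in T$, then Lemma~\ref{lem:chain} shows that $(y,-\varepsilon)$ is at distance more than $\delta$ from $T$, and so $|f(y)|=1$. By \eqref{eq:gauss}, $|F(y,1)|<\sigma/2$ has probability at most $0.03$. The vertices with a copy in $D$ have expected measure at most $0.02\,\mu(Y)$. Hence $\E\sum_x\mu(x)|f(x)|\ge0.95\,\mu(Y)>1/10$, and we can take $\Lambda=2/\delta=O(\sqrt{\log2N})$.

For (a), we apply this construction to an assignment of minimum load on $Y=V$, and use Lemma~\ref{lem:minor}. For (b), we take $Y$, $p$ and $\varphi$ from Lemma~\ref{lem:odd}. We use the construction if $\mu(Y)\ge1/2$, and otherwise we take $f=\varphi$ and $\Lambda=2/\rho$.

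For (c), we solve a second semidefinite program, in which $\lambda$ and $\ell$ are fixed. Its variables are vectors $w_x$ and numbers $p(x,z)\ge0$ for $z\in B(x,\Delta)$. It minimises the expression \eqref{eq:load}, with $X=Y=V$, subject to
\[
\norm{w_x}^2+\sum_zp(x,z)\ge1\quad(x\in V),\qquad\quad\norm{w_x+w_y}^2\le\bigl(2\lambda(xy)/\rho\bigr)^2\quad(xy\in E).
\]
Lemma~\ref{lem:odd} gives a solution of value $t^{O(1)}$, with $w_x=\varphi(x)$ and the assignment extended by zero. Given an optimal solution, let $Y\triangleq\{x:\sum_zp(x,z)\ge1/2\}$. Normalising $p$ on $Y$ at most doubles the load, so the construction above applies if $\mu(Y)\ge1/2$.

Otherwise, let $f(x)$ be $\inner g{w_x}$ truncated to $[-1,1]$, for a standard Gaussian vector $g$. Truncation is odd and $1$-Lipschitz, so $\E|f(x)+f(y)|\le2\lambda(xy)/\rho$. For $x\notin Y$ we have $\norm{w_x}^2\ge1/2$, and \eqref{eq:gauss} gives $\E|f(x)|\ge\frac12\Pr[\,|f(x)|\ge\frac12\,]\ge\frac15$. As $\mu(V\setminus Y)\ge1/2$, the lemma follows.
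\end{proof}

\begin{proof}[Proof of the second and third statements of Theorem~\ref{thm:main}]
Fix an optimal solution of \eqref{eq:sdpb}. For an induced subgraph $H$, let $\vol(H)$ be the sum of $c_zs_z$ over its vertices and edges. We start with $H=G$, and repeat the following round while $\vol(H)>0$.

Charge each vertex with its own term $c_xs_x$ and half of the term of each incident edge of $H$. Normalise these charges to a probability measure $\mu$, and apply Lemma~\ref{lem:sign} to $H$. We use (a) for the second statement, (b) for the existence claim in the third, and (c) for Min-UnCut. Choose $\theta$ uniformly from $(0,1)$, and define
\[
S\triangleq\bigl\{x:\bigl||f(x)|-\theta\bigr|<\Lambda s_x\bigr\},\quad L\triangleq\{x\notin S:f(x)\le-\theta\},\quad R\triangleq\{x\notin S:f(x)\ge\theta\}.
\]
Delete $S$, and delete every edge of $H-S$ that meets $L\cup R$ but does not join $L$ to $R$. The set $L\cup R$ is now a union of bipartite components, and we continue with $H-(L\cup S\cup R)$.

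Condition on $f$. A vertex $x$ is deleted with probability at most $2\Lambda s_x$. An edge $xy$ is deleted only if $\theta$ or $-\theta$ lies between $f(x)$ and $-f(y)$, at distance at least $\Lambda s_x$ from the first and at least $\Lambda s_y$ from the second. This has probability at most
\[
\bigl(|f(x)+f(y)|-\Lambda s_x-\Lambda s_y\bigr)_+ .
\]
In (a) and (b) this quantity is at most $\Lambda s_{xy}$. For Min-UnCut we have $s_x=s_y=0$, so by (c) its expectation is at most $\Lambda s_{xy}$. The expected cost of the round is therefore at most $2\Lambda\vol(H)$.

A vertex $x$ leaves $H$ with probability at least $|f(x)|$, so the expected remaining volume is at most $0.9\,\vol(H)$. Summing the geometric series bounds the total expected cost by $20\Lambda^*\cdot\sdpb$, where $\Lambda^*$ is the upper bound on $\Lambda$ from Lemma~\ref{lem:sign}. Each round removes a vertex with probability at least $1/10$, so the expected number of rounds is $O(n)$.

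When $\vol(H)=0$, we delete all elements of $H$ with $s_z>0$ at no cost. Every remaining edge has $v_x=-v_y$, so the remaining graph is bipartite.
\end{proof}

\subsection{Further discussion on the dependence on \texorpdfstring{$h$}{h}}

The first statement of Theorem~\ref{thm:main} is tight, by the hypercube example of~\cite{FHL}. Let $k=\lfloor\log_2(h-1)\rfloor$ and $V=\{0,1\}^k$, with uniform $\pi$, unit vertex costs and infinite edge costs. This graph has fewer than $h$ vertices, and hence no $K_h$ minor. Rescaling the solution $v_x=x$, $s_x=1/2$ gives $\sdpc\le2^k/k$. On the other hand, Harper's inequality~\cite{Har} shows that every cut of finite cost with $|L|\le|R|$ has $|S|=\Omega(|L\cup S|/\sqrt k)$, and so has sparsity $\Omega(2^k/\sqrt k)$. The integrality gap is therefore $\Omega(\sqrt{\log h})$.

\section{Proof of Lemma~\ref{lem:odd}}\label{sec:odd}

We first decompose $G$ into parts with no large clique minor and parts that are almost bipartite. We then replace the bipartite parts by shortcuts, and apply Theorem~\ref{thm:cover} to the resulting graph.

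\subsection{Two facts about clique minors}

\begin{theorem}[\cite{GGRSV}]\label{thm:ggrsv}
There is a constant $c_0$ with the following property. If a graph has no odd $K_t$ minor and has a $K_k$-model with $k\ge c_0t\sqrt{\log t}$, then there is a set $X$ of fewer than $8t$ vertices whose deletion leaves a bipartite block that meets every branch set disjoint from $X$.\footnote{The theorem is stated in~\cite{GGRSV} for one value of $k$, and extends to larger models. A further branch set that avoids $X$ and the block lies in a component with at most one neighbour in the block. It therefore cannot be adjacent to two branch sets that avoid $X$ and meet the block.}
\end{theorem}

A \emph{separation} of a graph is a pair $(P,Q)$ of vertex sets that cover the graph, with no edge between $P\setminus Q$ and $Q\setminus P$. Its \emph{order} is $|P\cap Q|$. It \emph{separates $W$ from} a set $M$ if $W\subseteq P$ and $M\subseteq Q\setminus P$. A family of vertex sets is \emph{$W$-linked} if no separation of order less than $|W|$ separates $W$ from one of its members. A clique model is \emph{rooted at $W$} if it has $|W|$ branch sets, each containing one vertex of $W$. The next lemma comes from the argument of Robertson and Seymour~\cite[Section~5]{RS}, which we include in the form we need.

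\begin{lemma}\label{lem:root}
A graph with a $W$-linked $K_k$-model, where $k>2|W|$, has a clique model rooted at $W$.
\end{lemma}
\begin{proof}
Let $r=|W|$. We use induction on the number of vertices, and allow any $W$-linked family of $k$ disjoint non-empty sets $M_i$ with two properties. If $M_i$ avoids $W$, then it is connected and adjacent to every other $M_j$. If $M_i$ meets $W$, then so does each of its components.

Suppose that a separation $(P,Q)$ of order $r$ with $Q\ne V$ separates $W$ from some $M_i$, and let $W'=P\cap Q$. Each $M_j\cap Q$ is non-empty, because every other $M_j$ is adjacent to $M_i$. A component of $M_j\cap Q$ that avoids $W'$ is a component of $M_j$ that avoids $W$, and so equals $M_j$. Hence the sets $M_j\cap Q$ have both properties in $G[Q]$ with respect to $W'$. They are $W'$-linked, since a violating separation $(P_1,Q_1)$ would give the violating separation $(P\cup P_1,Q_1)$ of $G$. By induction, $G[Q]$ has a model rooted at $W'$. Linkedness and Menger's theorem give $r$ disjoint paths from $W$ to $W'$ in $G[P]$, and we extend the model along them.

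Now assume that there is no such separation. Suppose that an edge $xy$ with $y\notin W$ does not join two different members of the family. Contract it, placing the new vertex in $W$ or in $M_i$ whenever one of its ends was there. Both properties persist. A separation violating linkedness would lift to a separation $(P,Q)$ of order exactly $r$ with $x,y\in P\cap Q$. Then $|P|>r$ and so $Q\ne V$, contrary to our assumption. Hence induction applies.

In the remaining case, every edge not contained in $W$ joins two different members. The members that avoid $W$ are then single vertices, and they form a clique of size at least $k-r>r$. This clique contains every non-isolated vertex outside $W$. If some $W_0\subseteq W$ had fewer than $|W_0|$ neighbours in the clique, the separation $(W\cup N(W_0),V\setminus W_0)$ would violate linkedness, where $N(\cdot)$ denotes the neighbourhood. Hall's theorem therefore matches $W$ into the clique, and the matching edges are the required branch sets.
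\end{proof}

\subsection{A decomposition with polynomial parameters}

Let $\kappa\triangleq16t$ and $k\triangleq\max\{\lceil c_0t\sqrt{\log t}\rceil,40t\}$. For a node $b$ of a rooted tree decomposition, let $W_b$ be the intersection of its bag with the bag of its parent, which is empty at the root. Let $I_b$ be the set of vertices that occur only in the bags of $b$ and its descendants. Every edge leaving $I_b$ ends in $W_b$. The \emph{torso} of $b$ is the graph induced by its bag, with a clique added on its intersection with each neighbouring bag.

\begin{lemma}\label{lem:dec}
A graph $G$ with no odd $K_t$ minor has a rooted tree decomposition in which every node $b$ is of one of two kinds.
\begin{enumerate}
\item A \emph{plain} node has a torso with no $K_{k+2\kappa}$ minor.
\item A \emph{bipartite} node has a bag partitioned into sets $A_b\supseteq W_b$ and $U_b$, such that $|A_b|\le24t$, the graph $G[U_b]$ is bipartite, and the bag of every child contains at most one vertex of $U_b$.
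\end{enumerate}
\end{lemma}
\begin{proof}
A \emph{piece} is a pair $(I,W)$ of disjoint vertex sets such that $|W|\le\kappa$ and every edge leaving $I$ ends in $W$. It is \emph{linked} if $G[I\cup W]$ has a $W$-linked $K_k$-model. Starting from $(V,\emptyset)$, we alternate between two steps. Each creates a node whose bag contains $W$, and partitions the rest of $I$ into pieces whose second sets lie in that bag.

\emph{Step 1: from a piece to a plain node with linked children.} We maintain a set $R$ with $W\subseteq R\subseteq I\cup W$, and linked pieces $(I_j,S_j)$ such that $S_j\subseteq R$ and the sets $I_j$ partition $I\setminus R$. Initially $R=I\cup W$. Let $T$ be $G[R]$ with a clique added on every $S_j$. If $T$ has no $K_{k+\kappa}$ minor, we stop and take $R$ as the bag. Adding a clique on $W$ cannot create a $K_{k+2\kappa}$ minor, so the node is plain.

Otherwise, fix a $K_{k+\kappa}$-model in $T$. Choose a separation $(P,Q)$ of $T$ of minimum order that separates $W$ from one of its branch sets, and let $S=P\cap Q$. The separation $(W,R)$ is a candidate, so $|S|\le\kappa$. At least $k$ branch sets avoid $S$, and they all lie in $Q\setminus P$ because they are pairwise adjacent. Let $J$ be the set of indices $j$ for which $S_j$ meets $Q\setminus P$. As $S_j$ is a clique of $T$, we have $S_j\subseteq Q$ for $j\in J$. Hence
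\[
I'\triangleq(Q\setminus P)\cup\bigcup_{j\in J}I_j
\]
forms a piece $(I',S)$. We claim that it is linked.

For each $j\in J$, Lemma~\ref{lem:root} gives a model rooted at $S_j$ in $G[I_j\cup S_j]$. For $x\in Q$, let $V_x$ be the union of $\{x\}$ and the branch sets of these models that contain $x$. The sets $V_x$ are disjoint and connected in $G[I'\cup S]$. Moreover, $V_x$ is adjacent to $V_y$ whenever $xy$ is an edge of $T$ with $x\in Q\setminus P$. Replacing each $x$ by $V_x$ therefore turns $k$ of the branch sets in $Q\setminus P$ into a $K_k$-model in $G[I'\cup S]$.

Suppose that a separation $(P_1,Q_1)$ of this graph, of order less than $|S|$, separates $S$ from one of the new branch sets. Define
\[
C\triangleq\{x\in Q:V_x\subseteq Q_1\setminus P_1\},\qquad S'\triangleq\{x\in Q:V_x\text{ meets }P_1\cap Q_1\}.
\]
Then $|S'|<|S|$. The set $C$ lies in $Q\setminus P$ and contains a branch set of the model in $T$, and every edge of $T$ leaving $C$ ends in $S'$. So $(R\setminus C,\,C\cup S')$ contradicts the choice of $(P,Q)$, which proves the claim. We replace the pieces indexed by $J$ with $(I',S)$, replace $R$ with the smaller set $P$, and repeat.

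\emph{Step 2: from a linked piece to a bipartite node.} Apply Theorem~\ref{thm:ggrsv} to the linked model in $G_0=G[I\cup W]$, and let $U$ be the vertex set of the resulting block of $G_0-X$. Set $A_b\triangleq X\cup W$ and $U_b\triangleq U\setminus W$. The set $U_b$ is non-empty, since $|U|\ge k-8t>\kappa$.

Every component $C$ of $G_0-(X\cup U)$ has at most one neighbour in $U$, because $U$ is a block. Let $X_C$ consist of $X$ and this neighbour, if it exists, so that $|X_C|\le8t$. We claim that $|W\cap C|\le|X_C|$. Otherwise the separation $(C\cup X_C\cup W,\ V(G_0)\setminus C)$ has order less than $|W|$. Some branch set avoids the intersection of its two sides. This branch set avoids $X$, so it meets $U$, and being connected it avoids $C$. The separation thus separates $W$ from a branch set, contradicting linkedness.

Hence $(C\setminus W,\ X_C\cup(W\cap C))$ is a piece, and its second set contains at most one vertex of $U_b$. These pieces, for $C\not\subseteq W$, are the children of $b$. Their first sets are smaller than $I$, so the construction terminates.
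\end{proof}

\subsection{Constructing the assignment and the partial colouring}

\begin{proof}[Proof of Lemma~\ref{lem:odd}]
We may assume that $G$ is connected. Take the decomposition of Lemma~\ref{lem:dec}, and let $b$ and $b'$ range over its bipartite nodes. We use two of its properties.
\begin{enumerate}
\item[(i)] We have $U_b\subseteq I_b$. If $b\ne b'$, then $U_b\cap I_{b'}=\emptyset$ or $U_{b'}\cap I_b=\emptyset$.
\item[(ii)] Every component of $G[I_b\setminus(A_b\cup U_b)]$ has at most one neighbour in $U_b$.
\end{enumerate}
The first holds because $I_{b'}$ avoids the bag of $b$ unless $b$ is a descendant of $b'$. The second holds because such a component lies in $I_a$ for a single child $a$ of $b$. We define
\[
Z_b\triangleq\{x\in U_b:\ell(x,A_b)>8\rho\},\qquad Z\triangleq\bigcup_bZ_b,\qquad Y\triangleq\{x:\ell(x,Z)>2\rho\}.
\]
By (i), a path between $Z_b$ and $Z_{b'}$ meets $W_b$ or $W_{b'}$. Hence distinct sets $Z_b$ are at distance more than $8\rho$.

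\emph{The partial colouring.} Call an edge \emph{short} if $\lambda(xy)<\rho$. We claim that the short edges form a bipartite graph on $O\triangleq\{x:\ell(x,Z)<3\rho\}$. Suppose that they contain an odd cycle. As the sets $Z_b$ are far apart, all its vertices are within distance less than $3\rho$ of the same $Z_b$. Their shortest paths to $Z_b$ avoid $A_b$, and so lie in $I_b\setminus A_b$.

Since $G[U_b]$ is bipartite, the cycle meets a component $C$ as in (ii). This component has a unique neighbour $o\in U_b$, and the cycle lies in $C\cup\{o\}$. The shortest paths just mentioned pass through $o$, so every vertex of the cycle is at distance less than $3\rho$ from $o$. Fix a shortest path from $o$ to each of them. The cycle is odd, so it has an edge whose two paths have the same parity. This gives an odd closed walk of length less than $7\rho<4$, a contradiction.

Let $\chi:O\to\{\pm1\}$ be a proper colouring of this bipartite graph. We set
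\[
\varphi(x)\triangleq\chi(x)\cdot\min\{1,\ 3-\ell(x,Z)/\rho\}\quad\text{for }x\in O,
\]
and $\varphi=0$ elsewhere. The function $|\varphi|$ is $(1/\rho)$-Lipschitz and equals $1$ outside $Y$. A short edge satisfies $|\varphi(x)+\varphi(y)|=\bigl||\varphi(x)|-|\varphi(y)|\bigr|\le\lambda(xy)/\rho$. Every other edge satisfies $|\varphi(x)+\varphi(y)|\le2\le2\lambda(xy)/\rho$.

\emph{An auxiliary graph.} We form $G'$ from $G$ by deleting the edges inside each $U_b$, and adding all edges between $U_b$ and $A_b$. Every edge $xy$ of $G'$ is given the length $\ell(x,y)$, so its distance $\ell'$ satisfies $\ell'\ge\ell$.

The same tree decomposition is valid for $G\cup G'$. If an edge added for $b$ lies in the bag of another node, then it lies in the intersection of that bag with a neighbouring bag, so it already belongs to that torso. Hence the plain torsos gain no edges. In the torso of $G'$ at a bipartite node $b$, the set $U_b$ is independent, so that torso has no $K_{24t+2}$ minor. A clique minor of a graph is a minor of one of its torsos. It follows that $G'$ has no $K_{k+2\kappa}$ minor.

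We claim that
\begin{equation}\label{eq:short}
x\in Y\ \text{ and }\ \ell(x,y)\le2\rho\qquad\Longrightarrow\qquad\ell'(x,y)\le18\rho .
\end{equation}
Take a shortest path from $x$ to $y$ in $G$. Choose a subsequence $x=x_0,\dots,x_r=y$ of it, with as few terms as possible, in which consecutive terms are adjacent in $G\cup G'$. Then $\sum_i\ell(x_i,x_{i+1})=\ell(x,y)$, so we are done if every step is an edge of $G'$.

Otherwise, some step $x_ix_{i+1}$ lies inside a set $U_b$. No term belongs to $A_b$, since it would be adjacent to both $x_i$ and $x_{i+1}$, and we could shorten the sequence. Hence the whole sequence lies in $I_b$. By (i), the same cannot happen for a second node, so every step that is not an edge of $G'$ lies in this one set $U_b$. Let $z$ and $z'$ be the first and last terms in $U_b$. Since $x\in Y$ and $\ell(x,z)\le2\rho$, we have $z\notin Z_b$, so some $a\in A_b$ has $\ell(z,a)\le8\rho$. Replacing the part between $z$ and $z'$ by the two edges $za$ and $az'$ gives a walk in $G'$ and adds at most $16\rho$ to the length. This proves \eqref{eq:short}.

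\emph{The assignment.} Apply Theorem~\ref{thm:cover} to $G'$, and fix a representative in each cluster. Assign $y\in Y$ to the representative of a cluster $C(y)$ that contains its $\ell'$-ball of radius $18\rho=\Delta/\beta$. Since $\ell\le\ell'$, this representative lies in $B(y,\Delta)$. Suppose that $B(x,\rho)$ contains a vertex $y_0\in Y$. By \eqref{eq:short}, we have $y_0\in C(y)$ for every $y\in Y\cap B(x,\rho)$. The load is therefore at most $(k+2\kappa)^{O(1)}=t^{O(1)}$.
\end{proof}

\section{Concluding remarks}

We have shown that the loss of semidefinite rounding for these partitioning problems is governed by the order of the largest clique minor, and for bipartisation by the order of the largest odd clique minor. For odd cycle transversal with an excluded odd minor, we bound the integrality gap but do not give a polynomial-time rounding; an efficient construction of the decomposition in Lemma~\ref{lem:dec} would provide one. It would also be interesting to reach the ratio $O(\sqrt{\log h})$ in almost-linear time, and to find an analogue of the load for directed cuts.

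\end{document}
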